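\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\D}{\mathbf D}
\newcommand{\Sc}{\mathbf S}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dist}{dist}

\title[The Weil--Petersson distance]{The Weil--Petersson distance on the $p$-integrable Teichm\"uller space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{universal Teichm\"uller space, Weil--Petersson distance, Loewner energy, Liouville measure, bi-Lipschitz embedding}
\subjclass[2020]{30C62, 30F60, 32G15}

\begin{document}

\begin{abstract}
We determine the Weil--Petersson distance on the $p$-integrable Teichm\"uller space $T_p$ up to a factor depending only on $p$, by Schwarzian derivatives for $p\geq1$ and by an explicit double integral over the circle for $p>1$. It follows that the Loewner energy of a Jordan curve is comparable to the square of its Weil--Petersson distance from the circle, and that $T_p$ has an equivariant bi-Lipschitz embedding into $L^p$ for $p>1$.
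\end{abstract}

\maketitle

\section{Introduction}

The points of the {\it universal Teichm\"uller space} $T$ are the classes $[h]$ of quasisymmetric homeomorphisms $h$ of the unit circle $\Sc$ modulo post-composition by M\"obius transformations. Such an $h$ is the boundary value of a quasiconformal self-map $f^\mu$ of the unit disk $\D$, whose complex dilatation $\mu$ lies in the open unit ball $M(\D)$ of $L^\infty(\D)$. It is also a {\it conformal welding} $h=g^{-1}\circ f|_{\Sc}$, where $g:\D\to\Omega$ and $f:\D^*\to\Omega^*$ map $\D$ and the exterior disk $\D^*$ conformally onto the two sides of a quasicircle $\Gamma$. The {\it Bers embedding} of $T$ is given by the Schwarzian derivative $\Phi(h)=S_f$, and $\Phi(h^{-1})$ is the reflection of $S_g$. General references are \cite{Le,Na}.

We write $\rho|dz|$ for the hyperbolic metric of curvature $-1$, $\dist$ for its distance, $B(z,r)$ for its disks, and $A$ for its area. For a function or a Beltrami coefficient, $\Vert\cdot\Vert_p$ is the norm of $L^p(A)$. For a holomorphic quadratic differential $\varphi$, $\Vert\varphi\Vert_p$ is the norm of the function $|\varphi|\rho^{-2}$.

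Let $1\leq p<\infty$ and $M_p(\D)=M(\D)\cap L^p(A)$. The boundary values of $f^\mu$ for $\mu\in M_p(\D)$ form a group $W_p$, and their classes form the {\it $p$-integrable Teichm\"uller space} $T_p$. Wei and Matsuzaki \cite[Sect.4]{WM} proved that $\Phi$ identifies $T_p$ with an open set in the Banach space $\mathcal A_p$ of differentials on $\D^*$ with $\Vert\varphi\Vert_p<\infty$, that the projection $M_p(\D)\to T_p$ is holomorphic for the norm $\Vert\mu\Vert_\infty+\Vert\mu\Vert_p$, and that right translations are biholomorphic.

\begin{definition}
The {\it $p$-Weil--Petersson metric} is the right-invariant Finsler metric on $T_p$ that equals $\Vert\varphi\Vert_p$ on the tangent space $\mathcal A_p$ at the origin. Its distance is denoted by $d_p$. We put $|h|_p=d_p([\id],[h])$ for $h\in W_p$, and $|h|_p=\infty$ for any other homeomorphism.
\end{definition}

Thus $d_p([h],[k])=|h\circ k^{-1}|_p$, $|h^{-1}|_p=|h|_p$, and $|h\circ k|_p\leq|h|_p+|k|_p$. The notation $X\lesssim Y$ means $X\leq CY$ with $C$ depending {\it only on $p$}, and $X\asymp Y$ means $X\lesssim Y\lesssim X$. All homeomorphisms preserve orientation.

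For $p=2$, the metric was studied by Cui \cite{Cu} and by Takhtajan and Teo \cite{TT}, who showed that it is K\"ahler and negatively curved. Sharon and Mumford \cite{SM} proposed $d_2$ as a distance between planar shapes. Matsuzaki \cite{Mat} used $d_p$ for $p\geq2$ to study groups of circle diffeomorphisms.

Many criteria for the finiteness of $|h|_p$ are known. For $p>1$, one is that $h$ is absolutely continuous and $\log|h'|$ lies in the $p$-Besov space; see \cite{Sh} for $p=2$ and \cite[Th.5.5]{WM}. Others are in \cite{Bi,FVW,MY} and in the survey \cite{Wa2}. These criteria do not determine the size of $|h|_p$ far from the origin, where the quasisymmetry constant of $h$ is not under control.

The best known quantity attached to $T_2$ is the {\it Loewner energy} $I^L(\Gamma)$. Up to constant factors, it is the K\"ahler potential of \cite{TT} (Wang \cite{Wa}) and a renormalized volume in hyperbolic $3$-space \cite{BBVW,Mar}. Brock's theorem \cite{Br}, which compares volume with Weil--Petersson distance for a surface of finite type, suggests comparing $I^L$ with $d_2$. Bridgeman, Bromberg, Vargas Pallete and Wang \cite{BBVW} bounded $|h|_2$ by a linear function of $I^L(\Gamma)$.

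In this paper, we determine $d_p$ on the whole of $T_p$ up to a bounded factor. We prove
$$
|h|_p\asymp\Vert S_f\Vert_p+\Vert S_g\Vert_p\quad(p\geq1),
\qquad I^L(\Gamma)\asymp|h|_2^2
$$
(Theorems \ref{schwarzian} and \ref{loewner}). For $p>1$ and every homeomorphism $h$ of $\Sc$, we also prove
\begin{equation}\label{formula}
|h|_p^p\asymp\int_{\Sc}\int_{\Sc}
\left|\left(\frac{|h'(x)||h'(y)|}{|h(x)-h(y)|^2}\right)^{\frac1p}
-\left(\frac1{|x-y|^2}\right)^{\frac1p}\right|^p|dx||dy|
\end{equation}
(Theorem \ref{liouville}). This gives an equivariant bi-Lipschitz embedding of $T_p$ into $L^p$ (Theorem \ref{embedding}). In particular, $T_2$ is bi-Lipschitz equivalent to a subset of Hilbert space in spite of its negative curvature. We deduce that every element of $W_p$ has translation length zero, and that a non-abelian subgroup with a bounded orbit has a fixed point. The main new tool is a bound for the distance by the capacity of the support of a Beltrami coefficient, independent of its dilatation (Lemma \ref{capacity}).

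\section{The derivative of the Bers embedding}

For $\nu\in L^\infty(\Omega)$, let
$$
P\nu(w)=-\frac6\pi\int_\Omega\frac{\nu(z)}{(z-w)^4}\,dxdy\qquad(w\in\Omega^*).
$$
We always carry a tangent vector at $[h]$ to the origin by the right translation $[k]\mapsto[k\circ h^{-1}]$. The following facts are classical; see \cite{Le}, \cite[Chap.3]{Na} and \cite[Chap.1]{TT}.

\begin{itemize}
\item[(a)] A $C^1$ path $\mu_t$ in $M(\D)$ projects to a path in $T$ with velocity $P\nu_t$, where $\Omega=\D$ and $|\nu_t\circ f^{\mu_t}|=|\dot\mu_t|/(1-|\mu_t|^2)$.
\item[(b)] The derivative of $\Phi$ at $[h]$ sends the tangent vector $P\nu$, $\nu\in L^\infty(\D)$, to $f^*P(g_*\nu)$.
\item[(c)] The Ahlfors--Weill coefficient $\sigma(\varphi)$ satisfies $|\sigma(\varphi)(1/\bar z)|=2|\varphi(z)|\rho^{-2}(z)$ and $P\sigma(\varphi)=\varphi$. If $\Vert\varphi\Vert_\infty<1/2$, it represents the point $\Phi^{-1}(\varphi)$.
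\item[(d)] $\Vert\Phi(f^\mu|_{\Sc})\Vert_\infty\leq\frac32\Vert\mu\Vert_\infty$.
\end{itemize}

\begin{lemma}\label{lipschitz}
We have $\Vert P\nu\Vert_p\leq24\Vert\nu\Vert_p$ for every quasicircle. Moreover,
$$
\Vert\Phi(h\circ k)-\Phi(k)\Vert_p\leq48|h|_p
$$
for all quasisymmetric $h$ and $k$. In particular, $\Vert S_f\Vert_p$ and $\Vert S_g\Vert_p$ are at most $48|h|_p$.
\end{lemma}

\begin{proof}
By M\"obius invariance, assume $\infty\in\Gamma$. If $\delta$ is the Euclidean distance to $\Gamma$, then $1/(2\delta)\leq\rho\leq2/\delta$ on both sides. With respect to $A$, the operator $\nu\mapsto\rho^{-2}P\nu$ has a kernel of modulus $\frac6\pi|z-w|^{-4}\rho^{-2}(z)\rho^{-2}(w)$. Its integral in either variable is at most $\frac6\pi\cdot\pi\delta^{-2}\cdot4\delta^2=24$. The Schur test gives the first claim.

Let $[h_t]$ be a path in $T_p$ from $[\id]$ to $[h]$ with velocity $\varphi_t$. The path $[h_t\circ k]$ in $T$ has the same velocity. By (b) and (c), the derivative of $\Phi(h_t\circ k)$ has norm at most $24\Vert\sigma(\varphi_t)\Vert_p=48\Vert\varphi_t\Vert_p$. Integration gives the second claim. For the last one, take $k=\id$ and use both $h$ and $h^{-1}$.
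\end{proof}

Let $A_\mu$ be the pull-back of $A$ by $f^\mu$. By (a) and Lemma \ref{lipschitz}, a $C^1$ path $\mu_t$ in $M_p(\D)$ projects to a path in $T_p$ of speed at most
\begin{equation}\label{speed}
24\left(\int_{\D}\left(\frac{|\dot\mu_t|}{1-|\mu_t|^2}\right)^pdA_{\mu_t}\right)^{\frac1p}.
\end{equation}
We denote by $\mu^\#(z)$ the essential supremum of $|\mu|$ on $B(z,1)$.

\begin{lemma}\label{small}
If $h=f^\mu|_{\Sc}$ and $\Vert\mu\Vert_\infty\leq1/2$, then $|h|_p\lesssim\Vert\mu^\#\Vert_p$. If $\Vert\mu\Vert_\infty\leq1/6$, then also $|h|_p\lesssim\Vert\Phi(h)\Vert_p$.
\end{lemma}

\begin{proof}
For $0\leq t\leq1$, the map $f^{t\mu}$ is $3$-quasiconformal, so $A_{t\mu}(B(z,1))\lesssim1$. By Fubini's theorem,
$$
\int_{\D}|\mu|^pdA_{t\mu}\asymp\int_{\D}\int_{B(z,1)}|\mu|^pdA_{t\mu}\,dA(z)\lesssim\Vert\mu^\#\Vert_p^p.
$$
The first claim follows from \eqref{speed} for the path $t\mu$.

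In the second case, $\varphi=\Phi(h)$ satisfies $\Vert\varphi\Vert_\infty\leq1/4$ by (d). We apply the first claim to $\sigma(\varphi)$. The mean value inequality gives $\Vert\sigma(\varphi)^\#\Vert_p\lesssim\Vert\varphi\Vert_p$.
\end{proof}

\begin{remark}
The estimates of this section are essentially those of \cite[Chap.1, Sect.2]{TT} and \cite[Lem.3.2]{WM}. We have included proofs because we need constants that do not depend on the point of $T$.
\end{remark}

\section{Capacity and large dilatation}

We remove the bound on $\Vert\mu\Vert_\infty$ from Lemma \ref{small}. The idea is to stretch a collar around the set where $\mu$ is large. This makes the hyperbolic area of the set small, and the conformal structure on it can then be changed at almost no cost.

For a real, continuous, compactly supported $u\in W^{1,2}(\D)$, let $\mathcal D(u)=\int_{\D}|\nabla u|^2dxdy$. The bottom of the spectrum of the hyperbolic plane is $1/4$, that is,
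\begin{equation}\label{poincare}
\int_{\D}u^2dA\leq4\mathcal D(u).
\end{equation}

\begin{lemma}\label{capacity}
Let $u$ be as above, with $0\leq u\leq1$ and $u=1$ on a compact set $E$. If $\mu\in M(\D)$ vanishes outside $E$, then $h=f^\mu|_{\Sc}$ satisfies
$$
|h|_p\lesssim\mathcal D(u)^{\frac1p}.
$$
\end{lemma}

\begin{proof}
For $\nu\in M(\D)$ and a real function $v$, the chain rule gives
$$
\mathcal D_\nu(v):=\mathcal D(v\circ(f^\nu)^{-1})
=4\int_{\D}\frac{|v_{\bar z}-\nu v_z|^2}{1-|\nu|^2}\,dxdy.
$$
Where $\nu=(\tanh s)\,v_{\bar z}/v_z$, the integrand, including the factor $4$, equals $e^{-2s}|\nabla v|^2$.

For $n\geq0$, put
$$
U_n=\{u>1-2^{-n}\},\qquad u_n=2^n(u-1+2^{-n})^+.
$$
Then $u_n\geq1/2$ on $U_{n+1}$. Let $\omega=u_{\bar z}/u_z$ where $\nabla u\neq0$, and $\omega=0$ elsewhere. Note that $\omega=0$ a.e.\ on $E$. For $t\geq0$, define
$$
s_t=\int_0^t\mathbf 1_{U_{\lfloor t'\rfloor+1}}\,dt',\qquad\nu_t=\omega\tanh s_t.
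$$
For $0\leq\lambda\leq1$, the coefficient $\nu=\nu_t+\lambda\mu$ lies in $M(\D)$ and has compact support.

Suppose $t\geq n$. Then $s_t\geq n$ on $U_n$. Almost everywhere, $\nabla u_n$ equals $2^n\nabla u$ on $U_n\setminus E$ and vanishes elsewhere. Hence $\mathcal D_\nu(u_n)\leq q^n\mathcal D(u)$, where $q=4e^{-2}<1$. Applying \eqref{poincare} to $u_n\circ(f^\nu)^{-1}$, we obtain
\begin{equation}\label{area}
A_{\nu_t+\lambda\mu}(U_{n+1})\leq16q^n\mathcal D(u)\qquad(t\geq n,\ 0\leq\lambda\leq1).
\end{equation}

For an integer $m$, we join $0$ to $\mu$ in $M_p(\D)$ by three piecewise $C^1$ paths. The first is $\nu_t$, with $t$ from $0$ to $m$. The second is $\nu_m+\lambda\mu$, with $\lambda$ from $0$ to $1$. The third is $\nu_t+\mu$, with $t$ from $m$ to $0$.

On the first and third paths, $|\dot\nu|/(1-|\nu|^2)\leq\mathbf 1_{U_{n+1}}$ for $n<t<n+1$. On the second, only the coefficient on $E\subset U_{m+1}$ changes. By \eqref{speed} and \eqref{area},
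$$
|h|_p\leq48\sum_{n=0}^{m-1}\bigl(16q^n\mathcal D(u)\bigr)^{\frac1p}
+\frac{24}{1-\Vert\mu\Vert_\infty^2}\bigl(16q^m\mathcal D(u)\bigr)^{\frac1p}.
$$
The last term tends to $0$ as $m\to\infty$, and the series converges.
\end{proof}

\begin{proposition}\label{upper}
Let $h=f^\mu|_{\Sc}$ with $\mu\in M(\D)$. Then $|h|_p\lesssim\Vert\mu^\#\Vert_p$. Moreover, if $|\mu|\leq1/6$ outside a closed set $E\subset\D$ whose open $1$-neighborhood has area $N$, then
$$
|h|_p\lesssim N^{\frac1p}+\Vert\Phi(h)\Vert_p.
$$
\end{proposition}

\begin{proof}
We begin with the second claim. We may assume $N<\infty$, so $E$ is compact. Let $\mu_0=\mu\mathbf 1_{\D\setminus E}$ and $k=f^{\mu_0}|_{\Sc}$, and write $h=h_0\circ k$. The extension $f^\mu\circ(f^{\mu_0})^{-1}$ of $h_0$ is conformal outside $f^{\mu_0}(E)$. The function
$$
u=(1-\dist(\cdot,E))^+\circ(f^{\mu_0})^{-1}
$$
equals $1$ on that set, and $\mathcal D(u)\leq\frac75N$. Thus $|h_0|_p\lesssim N^{1/p}$ by Lemma \ref{capacity}. Lemmas \ref{small} and \ref{lipschitz} give
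$$
|k|_p\lesssim\Vert\Phi(k)\Vert_p\leq\Vert\Phi(h)\Vert_p+48|h_0|_p,
$$
and the second claim follows.

For the first claim, let $E$ be the essential support of $\mathbf 1_{\{|\mu|>1/6\}}$. Then $\mu^\#>1/6$ on its $1$-neighborhood, so $|h_0|_p\lesssim N^{1/p}\leq6\Vert\mu^\#\Vert_p$. Also $|k|_p\lesssim\Vert\mu^\#\Vert_p$ by Lemma \ref{small}.
\end{proof}

We next express these bounds in terms of $h$ alone. For $z\in\D$, let $\tau_z(\zeta)=(\zeta+z)/(1+\bar z\zeta)$. For a homeomorphism $h$ of $\Sc$, put
$$
\beta_h(z)=\inf_M\,\sup_{\Sc}|M\circ h\circ\tau_z-\id|,
$$
where $M$ runs over the automorphisms of $\D$. An automorphism that moves $0$ by a distance $d$ is $e^d$-Lipschitz on $\Sc$. Conjugating by it, we see that
\begin{equation}\label{harnack}
\beta_h(z')\leq e^{\dist(z,z')}\beta_h(z).
\end{equation}

\begin{proposition}\label{beta}
If $h$ is a homeomorphism with $\Vert\beta_h\Vert_p<\infty$, then $h=f^\mu|_{\Sc}$ for some $\mu\in M(\D)$ with $\Vert\mu^\#\Vert_p\lesssim\Vert\beta_h\Vert_p$. Moreover, there is an absolute constant $\delta_0>0$ such that every quasisymmetric $h$ satisfies
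$$
|h|_p\lesssim A(\{\beta_h>\delta_0\})^{\frac1p}+\Vert\Phi(h)\Vert_p.
$$
\end{proposition}

\begin{proof}
We use the barycentric extension $w=w(z)$ of $h$, defined by
$$
\int_{\Sc}\frac{h(\zeta)-w}{1-\bar wh(\zeta)}\,\frac{1-|z|^2}{|\zeta-z|^2}\,|d\zeta|=0.
$$
By \cite[Th.1, 2]{DE}, it is a conformally natural diffeomorphism of $\D$ with boundary value $h$, and it is quasiconformal if $h$ is quasisymmetric. Its complex dilatation $\mu$ satisfies
\begin{equation}\label{DE}
|\mu(z)|\leq C\beta_h(z)
\end{equation}
with an absolute constant $C$. Indeed, by naturality and $|\mu|<1$, it is enough to consider $z=0$ and $h$ uniformly close to $\id$. The defining equation is smooth in $(h,z,w)\in C(\Sc)\times\D\times\D$ near $(\id,0,0)$, and its derivative in $w$ is invertible there. By the implicit function theorem, $\mu(0)$ is a smooth function of $h\in C(\Sc)$. It vanishes at $\id$, which gives \eqref{DE}.

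By \eqref{harnack} and \eqref{DE}, $\mu^\#\leq eC\beta_h$. If $\Vert\beta_h\Vert_p<\infty$, then $\beta_h$ tends to $0$ at $\Sc$ by \eqref{harnack}. Since $\mu$ is continuous, $\Vert\mu\Vert_\infty<1$. This proves the first claim. For the second, take $E=\{|\mu|\geq1/6\}$ in Proposition \ref{upper}. On its $1$-neighborhood, $\beta_h>\delta_0:=1/(18C)$.
\end{proof}

\section{Schwarzian derivatives and the Loewner energy}

We estimate the area in Proposition \ref{beta} by the Schwarzian derivatives on both sides of $\Gamma$. Define a function $s$ on $\Omega\cup\Omega^*$ by $s\circ g=|S_g|\rho^{-2}$ and $s\circ f=|S_f|\rho^{-2}$. To compare points that may lie on different sides, we use the M\"obius invariant quantity
$$
\Delta(w,w')=|w-w'|^2\rho(w)\rho(w')\qquad(w,w'\in\Omega\cup\Omega^*).
$$

For $z\in\D$, let $g_z=M\circ g\circ\tau_z$, where the M\"obius transformation $M$ is chosen so that $g_z(\zeta)=\zeta+O(\zeta^3)$. We call $z$ {\it flat} if $|g_z-\id|\leq\delta_1$ on $\overline{\D}$. The absolute constant $\delta_1\leq1/10$ is chosen so that
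\begin{equation}\label{flat}
\beta_{h^{-1}}(z)\leq\delta_0\quad\text{for every flat point }z.
\end{equation}
This is possible by Rad\'o's theorem \cite[Th.2.11]{Pom}: if parametrized Jordan curves converge uniformly to the identity of $\Sc$, then so do their normalized exterior Riemann maps. The corresponding weldings then converge uniformly to the identity as well.

\begin{theorem}\label{schwarzian}
For $p\geq1$ and every quasisymmetric $h=g^{-1}\circ f|_{\Sc}$,
$$
|h|_p\asymp\Vert S_f\Vert_p+\Vert S_g\Vert_p.
$$
\end{theorem}

\begin{proof}
The lower bound for $|h|_p$ is in Lemma \ref{lipschitz}. For the upper bound, assume that $\Sigma=\int_{\Omega\cup\Omega^*}s^pdA$ is finite. Let $\mathcal N$ be the set of non-flat points. By \eqref{flat} and Proposition \ref{beta} applied to $h^{-1}$, it suffices to prove $A(\mathcal N)\lesssim\Sigma$.

The set $\mathcal N$ is relatively compact in $\D$. Indeed, $s\circ g$ tends to $0$ at $\Sc$ by the mean value inequality, so $g_z\to\id$ locally uniformly as $|z|\to1$. The maps $g_z$ have uniformly quasiconformal extensions to the sphere, and hence the convergence is uniform on $\overline{\D}$.

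Fix a large integer $r$, independent of $h$, and take $\Lambda$ and $\varepsilon$ from Lemma \ref{branching} below. Let $Z$ be a maximal $\sqrt r$-separated subset of $\mathcal N$. It is finite, and $A(\mathcal N)\lesssim\#Z$. Let $Z_0$ consist of those $z\in Z$ for which there is a point $w_z$ with
$$
\Delta(g(z),w_z)\leq\Lambda,\qquad s(w_z)>\varepsilon.
$$

We first show that $\#Z_0\lesssim\Sigma$. The mean value inequality gives $\int_{B(w_z,1)}s^pdA\gtrsim1$, so we only need these disks to have bounded overlap. Assume $\infty\in\Gamma$, and let $\delta$ be the Euclidean distance to $\Gamma$. Since $\delta$ is $1$-Lipschitz and $\rho\asymp1/\delta$, every $w\in B(w_z,1)$ satisfies
$$
|g(z)-w|\lesssim\delta(w)\asymp\delta(g(z)).
$$
The points $g(z)$ are hyperbolically separated. Hence, for a given $w$, this holds for a bounded number of $z\in Z$.

We next show that $\#Z\lesssim\#Z_0$. For $z\in Z\setminus Z_0$, Lemma \ref{branching} gives ten points of $\mathcal N$ at distance $r$ from $z$, with mutual angles at least $1/r$. At least nine of them make an angle at least $1/(2r)$ with the geodesic ray from $z$ to $1\in\Sc$. For nine such points, choose a point of $Z$ within distance $\sqrt r$ of each, and call it a child of $z$. The nine points are at mutual distances at least $2r-O(\log r)$, so the nine children are distinct.

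If $y$ is a child of $z$, then $|\dist(y,z)-r|\leq\sqrt r$, and the angle at $z$ between $y$ and $1$ is at least $1/(3r)$. Thus $z$ lies within $O(\log r)$ of the ray from $y$ to $1$. Consequently all parents of $y$ lie within $O(\log r)$ of one geodesic segment of length $2\sqrt r$. They are $\sqrt r$-separated, so there are at most four of them when $r$ is large. This gives $9\,\#(Z\setminus Z_0)\leq4\,\#Z$, and hence $\#Z\leq\frac95\#Z_0$.
\end{proof}

\begin{lemma}\label{branching}
For every sufficiently large integer $r$, there are $\Lambda,\varepsilon>0$, independent of $\Gamma$, with the following property. Suppose that $z$ is not flat and that $s(w)\leq\varepsilon$ whenever $\Delta(g(z),w)\leq\Lambda$. Then the circle $\partial B(z,r)$ contains ten non-flat points whose mutual angles at $z$ are at least $1/r$.
\end{lemma}

\begin{proof}
Fix $r$ and suppose that there are counterexamples $\Gamma_n$ with $\Lambda_n\to\infty$ and $\varepsilon_n\to0$. By M\"obius invariance, assume that $z=0$ and that the conformal maps $g^{(n)}:\D\to\Omega_n$ satisfy $g^{(n)}(\zeta)=\zeta+O(\zeta^3)$. By the Koebe theorem, $\Delta$ is bounded on pairs at bounded hyperbolic distance. Hence the Schwarzian derivatives of $g^{(n)}$ tend to $0$, and $g^{(n)}\to\id$ locally uniformly in $\D$.

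Put $a=\tanh(r/2)$, and divide $\Sc$ into $r$ equal closed arcs. Call an arc $J$ good if $a\xi$ is flat for every $\xi\in J$. Fewer than twenty arcs fail to be good, since otherwise ten non-adjacent ones would give the required points. After passing to a subsequence, the good arcs do not depend on $n$. Let $\xi_j$ be their midpoints in cyclic order. Consecutive midpoints make an angle between $2\pi/r$ and $40\pi/r$.

The M\"obius transformation that normalizes $\tau_{a\xi}^{-1}\circ g^{(n)}\circ\tau_{a\xi}$ at $0$ tends to the identity, uniformly in $\xi$. For large $n$ and all $\xi$ in good arcs, flatness therefore gives
\begin{equation}\label{local}
|\tau_{a\xi}^{-1}\circ g^{(n)}\circ\tau_{a\xi}-\id|\leq1/5\quad\text{on }\overline{\D}.
\end{equation}
In particular, $\Omega_n^*$ contains the neighborhood $\tau_{a\xi}(\{|\zeta|>2\})$ of $\xi/a=\tau_{a\xi}(\infty)$.

We now determine the limit of $\Omega_n^*$. Let $J$ be the good arc with midpoint $\xi_j$. The domains $\Omega_n^*$ contain a fixed neighborhood of $J/a$ and omit a fixed neighborhood of $0$. After passing to a subsequence, their Riemann maps based at $\xi_j/a$ converge to a conformal map onto the Carath\'eodory kernel $G$. This domain contains $J/a$ and is disjoint from $\D$. On each compact subset of $G$, the functions $\Delta(0,\cdot)$ stay bounded, so $s\leq\varepsilon_n$ there for large $n$. Thus the limit map is M\"obius, and $G$ is a round disk on the sphere.

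The midpoint of the chord of $J/a$ has modulus $\cos(\pi/r)/a$, which is less than $1$ for large $r$. So $G$ is not a convex subset of the plane, and hence $\infty\in G$. It follows that the kernel $G$ is the same for all good arcs. Its complement is a closed Euclidean disk that contains $\D$ and omits all the points $\xi_j/a$. This disk misses the rays $[1/a,\infty]\xi_j$ and lies in $\{|\zeta|<1+\eta\}$, where $\eta=\eta(r)>0$ tends to $0$ as $r\to\infty$. For large $n$, we conclude that
$$
[0,a]\xi_j\subset\Omega_n,\qquad[1/a,\infty]\xi_j\subset\Omega_n^*,\qquad
\Gamma_n\subset\{1-\eta<|\zeta|<1+\eta\}.
$$

It remains to control the argument of $g^{(n)}$ on $\Sc$. Let $I_j$ be the image under $\tau_{a\xi_j}$ of the open half-circle centered at $\xi_j$. The map $\tau_{a\xi_j}$ preserves each side of the line $\mathbf R\xi_j$ and sends $[0,\infty]\xi_j$ onto $[a,1/a]\xi_j$. Hence \eqref{local} has three consequences:
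\begin{itemize}
\item $I_j$ and $g^{(n)}(I_j)$ lie within $3(1-a)$ of $\xi_j$;
\item $g^{(n)}$ keeps each endpoint of $I_j$ on its own side of $\mathbf R\xi_j$;
\item $g^{(n)}(\Sc\setminus I_j)$ misses $[a,1/a]\xi_j$, and so it misses the whole ray $[0,\infty]\xi_j$.
\end{itemize}
Since $1-a\leq2e^{-r}$, connectedness shows that the arc between $I_j$ and $I_{j+1}$ is mapped into the sector between the rays through $\xi_j$ and $\xi_{j+1}$. Therefore $|g^{(n)}-\id|\leq\eta+O(1/r)$ on $\Sc$. As $\infty\in\Omega_n^*$, the maximum principle gives the same bound on $\overline{\D}$. For large $r$, this says that $0$ is flat, a contradiction.
\end{proof}

We turn to $p=2$. The {\it Grunsky operator} of $g$ has the kernel
$$
G(z,w)=\frac1\pi\left(\frac{g'(z)g'(w)}{(g(z)-g(w))^2}-\frac1{(z-w)^2}\right)
$$
on the Bergman space of $\D$. For $h\in W_2$, it is a Hilbert--Schmidt operator, and its singular values $\lambda_j<1$ agree with those for $f$. We use two results of \cite[Chap.2]{TT}, stated for $I^L$ by means of \cite{Wa}. First,
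\begin{equation}\label{determinant}
I^L(\Gamma)=-12\sum_j\log(1-\lambda_j^2).
\end{equation}
Second, $I^L$ is smooth on $T_2$, and its derivative at $[h]$ in the direction $\varphi$ is an absolute constant times ${\rm Re}\int_{\D}\sigma(\varphi)S_g\,dxdy$. A Jordan curve has finite energy exactly when it is a quasicircle with $h\in W_2$ \cite{Wa}.

\begin{theorem}\label{loewner}
For every Jordan curve $\Gamma$ of finite Loewner energy with welding $h$,
$$
I^L(\Gamma)\asymp|h|_2^2\asymp\Vert S_f\Vert_2^2+\Vert S_g\Vert_2^2\asymp\sum_j\lambda_j^2,
$$
where the constants are absolute.
\end{theorem}

\begin{proof}
Along a unit speed path from the origin, $\Vert S_g\Vert_2\leq48t$ at time $t$ by Lemma \ref{lipschitz}. By the Cauchy--Schwarz inequality, the derivative of $I^L$ is then $O(t)$. Hence $I^L(\Gamma)\lesssim|h|_2^2$.

We have $G(z,z)=S_g(z)/(6\pi)$. The bound for point evaluation in the Bergman space gives
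$$
|G(z,z)|^2\leq\frac{\rho^2(z)}{4\pi}\Vert G(z,\cdot)\Vert_{L^2(dxdy)}^2.
$$
Integrating, we get $\Vert S_g\Vert_2^2\leq9\pi\sum\lambda_j^2$, and the same holds for $f$. Theorem \ref{schwarzian} and \eqref{determinant} now yield
$$
|h|_2^2\lesssim\Vert S_f\Vert_2^2+\Vert S_g\Vert_2^2\lesssim\sum_j\lambda_j^2\lesssim I^L(\Gamma).\qedhere
$$
\end{proof}

\begin{remark}
The bound of \cite{BBVW} has the form $|h|_2\lesssim1+I^L(\Gamma)$ and comes from the gradient flow of $I^L$, which involves one Schwarzian derivative. One is not enough in Theorem \ref{schwarzian}. For the ellipse given by $f(z)=z+c/z$, we have $\lambda_j=c^j$. As $c\to1$, this gives $|h|_2^2\asymp1/(1-c)$, whereas $S_f=-6c/(z^2-c)^2$ has $\Vert S_f\Vert_2^2\asymp\log(1/(1-c))$.
\end{remark}

\section{The distance formula by the Liouville measure}

We prove \eqref{formula}. From now on, $1<p<\infty$.

Let $\mathcal G$ be the space of oriented geodesics of $\D$, identified with the pairs $(x,y)$ of distinct points of $\Sc$. It carries the M\"obius invariant {\it Liouville measure} $dL=|dx||dy|/|x-y|^2$. A homeomorphism $h$ acts diagonally on $\mathcal G$, and we put $L_h(Q)=L(h(Q))$. The absolutely continuous part of $L_h$ is $R_hL$, where
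$$
R_h(x,y)=\frac{|h'(x)||h'(y)||x-y|^2}{|h(x)-h(y)|^2}
$$
and $h'$ is the derivative almost everywhere.

\begin{definition}
For a homeomorphism $h$ of $\Sc$, let $H_p(h)=\Vert R_h^{1/p}-1\Vert_{L^p(L)}$. The double integral in \eqref{formula} is $H_p(h)^p$.
\end{definition}

Four points in cyclic order determine a {\it box} $Q=[x_1,x_2]\times[x_3,x_4]$ and its conjugate $Q^\perp=[x_2,x_3]\times[x_4,x_1]$. Integration and Ptolemy's theorem give
\begin{equation}\label{ptolemy}
e^{-L(Q)}=\frac{|x_1-x_4||x_2-x_3|}{|x_1-x_3||x_2-x_4|},\qquad e^{-L(Q)}+e^{-L(Q^\perp)}=1.
\end{equation}

For a function $\psi\geq0$ on $\D$, let $X\psi(\gamma)=\int_\gamma\psi\,d\ell$ be its integral over $\gamma\in\mathcal G$ with respect to hyperbolic length. Estimates of the following type go back to Strichartz \cite{St}.

\begin{lemma}\label{xray}
For $1<q<\infty$, we have $\Vert X\psi\Vert_{L^q(L)}\leq C_q\Vert\psi\Vert_q$.
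\end{lemma}

\begin{proof}
In the half-plane model, let $\vartheta$ be the angle between a geodesic and the vertical. On a semicircle, $d\ell=d\vartheta/\sin\vartheta$ with $0<\vartheta<\pi$. Every positive power of $\sin\vartheta$ therefore has a finite integral that does not depend on the semicircle. By the H\"older inequality,
$$
(X\psi(\gamma))^q\leq C_q\int_\gamma\psi^q|\sin\vartheta|^{-\frac12}d\ell.
$$
On the unit tangent bundle, $d\ell\,dL$ is a constant multiple of $dA\,d\vartheta$. Since $|\sin\vartheta|^{-1/2}$ is integrable in $\vartheta$, the claim follows.
\end{proof}

\begin{theorem}\label{liouville}
For $p>1$ and every homeomorphism $h$ of $\Sc$,
$$
|h|_p\asymp H_p(h)\asymp\Vert\beta_h\Vert_p\asymp\inf\Vert\mu^\#\Vert_p,
$$
where the infimum is over the complex dilatations of quasiconformal extensions of $h$. In particular, $h\in W_p$ if and only if $H_p(h)<\infty$.
\end{theorem}

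\begin{proof}
By Propositions \ref{upper} and \ref{beta}, it suffices to prove $\Vert\beta_h\Vert_p\lesssim H_p(h)\lesssim|h|_p$.

For the first inequality, put $a=(1-R_h)^+$. Then $a\leq p|R_h^{1/p}-1|$ and $L_h\geq(1-a)L$. Fix $r_0$ such that every geodesic with $|x-y|\geq1/2$ meets $B(0,r_0)$. Let $b(z)$ be the integral of $a\,dL$ over the geodesics that meet $B(z,r_0)$. We claim that
\begin{equation}\label{pointwise}
\beta_h(z)\lesssim b(z).
\end{equation}

By M\"obius invariance, take $z=0$. As $\beta_h\leq2$, we may assume that $b=b(0)$ is small. For four points at mutual Euclidean distances at least $1/2$, we have $L_h(Q)\geq L(Q)-b$ and $L_h(Q^\perp)\geq L(Q^\perp)-b$. The second identity in \eqref{ptolemy} holds for both $L$ and $L_h$, so
$$
|e^{-L_h(Q)}-e^{-L(Q)}|\leq e^b-1.
$$
Thus $h$ changes the cross-ratio of the four points by $O(b)$. Normalize $h$ to fix $1$, $i$ and $-1$. Then it moves $-i$ by $O(b)$. Every $x\in\Sc$ is at distance at least $1/2$ from three of these four points, and the cross-ratio with those three shows that $|h(x)-x|\lesssim b$. This proves \eqref{pointwise}.

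Let $q$ be the exponent conjugate to $p$. For $\psi\geq0$, put $\tilde\psi(w)=\int_{B(w,r_0+1)}\psi\,dA$, so that $\Vert\tilde\psi\Vert_q\lesssim\Vert\psi\Vert_q$. A geodesic that meets $B(z,r_0)$ has length at least $1$ inside $B(z,r_0+1)$. By Fubini's theorem and Lemma \ref{xray},
$$
\int_{\D}b\psi\,dA\leq\int_{\mathcal G}a\,X\tilde\psi\,dL\lesssim H_p(h)\Vert\psi\Vert_q.
$$
Hence $\Vert\beta_h\Vert_p\lesssim\Vert b\Vert_p\lesssim H_p(h)$.

For the second inequality, note that $[k]\mapsto L_k(Q)$ is a smooth function on $T$ for each box $Q$, being the logarithm of a cross-ratio. Let $\dot L_\varphi(Q)$ be its derivative at the origin in the direction $\varphi\in\mathcal A_p$. We claim that every finite family of boxes with disjoint interiors satisfies
\begin{equation}\label{boxes}
\sum_Q|\dot L_\varphi(Q)|^pL(Q)^{1-p}\lesssim\Vert\varphi\Vert_p^p.
\end{equation}

Both sides are continuous in $\varphi$, so by density we may assume that $\varphi$ is holomorphic across $\Sc$. Take a coordinate in which $\D^*$ is the lower half-plane. Modulo quadratic polynomials, the vector field on the boundary corresponding to $\varphi$ is $v=2\,{\rm Re}\,F$, where $F'''=\varphi$ (see \cite{Ah}). Then $\dot L_\varphi(Q)=\int_QK\,dL$, where
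$$
K(x,y)=v'(x)+v'(y)-2\,\frac{v(x)-v(y)}{x-y}
=2\,{\rm Re}\int_x^y\frac{(\zeta-x)(y-\zeta)}{y-x}\,\varphi(\zeta)\,d\zeta.
$$
We integrate along the semicircle from $x$ to $y$, on which $|(\zeta-x)(y-\zeta)/(y-x)|=|{\rm Im}\,\zeta|$. This gives $|K|\leq X|\sigma(\varphi)|$. By the H\"older inequality, the left side of \eqref{boxes} is at most $\int_{\mathcal G}|K|^pdL$, and Lemma \ref{xray} proves the claim.

Let $[h_t]$ be a path in $T_p$ from $[\id]$ to $[h]$ with velocity $\varphi_t$. By \eqref{boxes} for the boxes $h_t(Q)$, the vector $(L_{h_t}(Q)^{1/p})_Q$ moves in $\ell^p$ with speed $\lesssim\Vert\varphi_t\Vert_p$. Therefore
$$
\sum_Q\left|\left(\frac{L_h(Q)}{L(Q)}\right)^{\frac1p}-1\right|^pL(Q)\lesssim|h|_p^p.
$$
Take all dyadic boxes of generation $n$ and let $n\to\infty$. The ratios converge to $R_h$ almost everywhere, and Fatou's lemma gives $H_p(h)\lesssim|h|_p$.
\end{proof}

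\begin{remark}
The representation of Teichm\"uller space by the measures $L_h$ is due to Bonahon \cite{Bon}. The cocycle $R_h^{1/p}-1$ was used for groups of diffeomorphisms by Navas \cite{Nav} for $p=2$, following Segal and Reznikov; see \cite{BFGM} for other $p$. Theorem \ref{liouville} shows that its norm measures the Weil--Petersson distance. It can be regarded as a uniform version of the Besov characterization in \cite[Th.5.5]{WM}.
\end{remark}

\section{The isometric action on integrable Teichm\"uller spaces}

We apply the distance formula to the geometry of $T_p$ and to the action of $W_p$ by right translations. The elements of $W_p$ are absolutely continuous by \cite[Th.5.5]{WM}. Hence
$$
U_h\xi=R_h^{1/p}\cdot(\xi\circ h)
$$
defines a linear isometry of $L^p(L)$ onto itself. Put $\iota([h])=R_h^{1/p}-1$. By the chain rule,
\begin{equation}\label{cocycle}
\iota([k\circ h])=U_h\iota([k])+\iota([h]).
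\end{equation}

\begin{theorem}\label{embedding}
For $p>1$, the map $\iota:(T_p,d_p)\to L^p(L)$ is a bi-Lipschitz embedding, equivariant with respect to an affine isometric action of $W_p$. In particular, $T_p$ contains no quasi-isometric copy of the hyperbolic plane or of the $3$-regular tree.
\end{theorem}

\begin{proof}
The equivariance is \eqref{cocycle}. It also gives
$$
\Vert\iota([k\circ h])-\iota([h])\Vert_{L^p(L)}=H_p(k)\asymp|k|_p=d_p([k\circ h],[h]).
$$
A quasi-isometric copy of either space would contain a bi-Lipschitz copy of the vertex set of the infinite binary tree. By Bourgain's theorem \cite{Bou}, a uniformly convex Banach space contains no such copy.
\end{proof}

\begin{proposition}
For $p>1$ and $h\in W_p$, the iterates satisfy $|h^n|_p=o(n)$. In particular, no element of $W_p$ translates a distance-minimizing geodesic line nontrivially.
\end{proposition}

\begin{proof}
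Let $c_n=\iota([h^n])$. For $n>0$, \eqref{cocycle} gives $c_n=\sum_{j=0}^{n-1}U_h^jc_1$ and $c_{-n}=-U_h^{-n}c_n$. By the mean ergodic theorem, $c_n/n$ converges in $L^p(L)$ to a $U_h$-invariant function $\xi$, and so $c_{-n}/n\to-\xi$. Since $c_{\pm n}\geq-1$, both $\xi$ and $-\xi$ are non-negative. Thus $\xi=0$, and Theorem \ref{liouville} gives the claim.
\end{proof}

\begin{proposition}\label{fixed}
For $p>1$, a non-abelian group $G$ of homeomorphisms of $\Sc$ is conjugate to a M\"obius group by an element of $W_p$ if and only if $\sup_{h\in G}H_p(h)<\infty$. Equivalently, a non-abelian subgroup of $W_p$ fixes a point of $T_p$ if and only if it has a bounded orbit.
\end{proposition}

\begin{proof}
The two statements are equivalent by Theorem \ref{liouville}, and a fixed point makes all orbits bounded. Conversely, assume that the orbit of the origin is bounded. By uniform convexity, the affine action of $G$ fixes a point $\xi$ in the closed convex hull of the orbit of $0$ in $L^p(L)$. Then $\xi\geq-1$, and $\xi-\iota([h])=U_h\xi$ for $h\in G$. For every box $Q$, it follows that
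\begin{equation}\label{escape}
\int_Q|R_h^{1/p}-(1+\xi)|^pdL=\int_{h(Q)}|\xi|^pdL.
\end{equation}

Since $\Vert\varphi\Vert_\infty\lesssim\Vert\varphi\Vert_p$, the orbit is also bounded in the Teichm\"uller distance. Compact groups of homeomorphisms of $\Sc$ are conjugate to rotation groups, so $G$ is not relatively compact. By the compactness of normalized $K$-quasiconformal maps, there are $h_n=M_n\circ k_n\in G$ such that $k_n$ converges uniformly to a homeomorphism $k$, while the M\"obius transformations $M_n$ diverge.

After passing to a subsequence, $h_n$ converges to a constant $x_0$ locally uniformly outside one point. Every pair in $h_n(Q)$ then has a coordinate within $o(1)$ of $x_0$. Hence the right side of \eqref{escape} tends to $0$ along $h_n$, and
$$
L_k(Q)=\lim_{n\to\infty}L_{h_n}(Q)=\int_Q(1+\xi)^pdL.
$$
Therefore $R_k^{1/p}-1=\xi$. Theorem \ref{liouville} shows that $k\in W_p$, and $G$ fixes $[k]$ because $\iota$ is injective and equivariant.
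\end{proof}

\begin{remark}
The approach to conjugacy through fixed points in $T_p$ is due to Matsuzaki \cite{Mat}, who obtained them for $p=2$, and for $p>2$ under a smallness assumption. The use of an invariant measure on $\mathcal G$ follows \cite{Nav}.
\end{remark}

\end{document}
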